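# All invariant measures of the attractive zero-range process, and convergence in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the invariant measures of the attractive zero-range process on an arbitrary countable set, with site-dependent Lipschitz rates and any jump kernel without positive recurrent states. Every invariant measure with finite mean jump rates is a mixture of product measures. No translation invariance is assumed, and the moment condition is automatic for bounded rates. For the site-disordered process on $\mathbb Z^d$, in any dimension and with any jump law, we also prove convergence from every ergodic initial state of finite density, and we give a criterion for convergence to the critical measure at almost all times. The criterion is necessary and sufficient for bounded configurations.

## 1. Introduction

### 1.1 The model

Let $V$ be countable and let $p$ be a stochastic matrix on $V$ with $p(x,x)=0$. In configuration $\eta$, a particle jumps from $x$ to $y$ at rate $g_x(\eta(x))p(x,y)$, where
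$$g_x(0)=0<g_x(1),\qquad 0\le g_x(k+1)-g_x(k)\le 1. \tag{1}$$
Any uniform Lipschitz bound reduces to (1) by a time change. The state space is the compact space $\mathbf X=(\mathbb N\cup\{\infty\})^V$, and $g_x(\infty)=\lim_k g_x(k)$. We also write $g_x$ for the function $\eta\mapsto g_x(\eta(x))$. The semigroup is $S_t$ and the generator is $L$.

A probability measure $\mu$ has *finite flux* if $\mu(g_x)<\infty$ for all $x$. Put
$$(\Pi w)(y)=\sum_x p(x,y)w(x).$$
For $\lambda:V\to[0,\infty)$ with $\lambda(x)\le g_x(\infty)$, let $\nu_\lambda$ be the product measure with
$$\nu_\lambda(\eta(x)=k)\ \propto\ \frac{\lambda(x)^k}{g_x(1)\cdots g_x(k)},$$
where by convention $\eta(x)=\infty$ if $\lambda(x)=g_x(\infty)$. Then $\nu_\lambda(g_x)=\lambda(x)$.

The **lattice model** is the following special case, studied in [BFL, FS, BMRS1].

- $V=\mathbb Z^d$ and $p(x,y)=p(y-x)$. The support of $p$ generates the group $\mathbb Z^d$. There is no condition on range, moments or drift.
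- $g_x=\alpha(x)g$, where $g(0)=0<g(1)$, $g$ is nondecreasing, $g(\infty)=1$, and $\alpha:\mathbb Z^d\to(0,1]$.

In this model $\nu_\lambda$ is invariant for each constant $\lambda\le\inf\alpha$.

### 1.2 Previous results

Andjel [A] determined all invariant measures in two cases: recurrent kernels, and nearest-neighbour walks on $\mathbb Z$ with bounded rates. He also determined the translation-invariant ones for random walks. Sethuraman [S] proved under mild conditions that the product invariant measures are extremal, leaving open whether there are others. Benjamini, Ferrari and Landim [BFL] raised this question for disordered systems. It was answered in [AFGL] for totally asymmetric nearest-neighbour jumps on $\mathbb Z$. To my knowledge it has remained open for general transient kernels.

With disorder there may be a finite critical density $\rho_c$ and a maximal invariant measure $\nu_c$. In any dimension, all limit points of the dynamics are dominated by $\nu_c$ [FS, BMRS1]. Convergence to $\nu_c$ follows if the initial law already dominates $\nu_c$.

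Sharper results concern nearest-neighbour jumps on $\mathbb Z$ with drift to the right. Extending [AFGL], Bahadoran, Mountford, Ravishankar and Saada [BMRS1, BMRS2] proved, under a convexity hypothesis, that the process converges to $\nu_c$ if and only if
$$\liminf_n\ n^{-1}\sum_{j<n}\eta_0(-j)\ge\rho_c. \tag{2}$$
They also showed that (2) is not sufficient for general kernels. In [BMRS3] they treated configurations with any asymptotic density and removed the convexity hypothesis for these, again for nearest-neighbour jumps on $\mathbb Z$. For homogeneous systems, see also [ACR], as well as [La] for product initial laws and [BM] for one-dimensional exclusion.

### 1.3 New results

**Theorem 1 (classification).** *Assume (1), and that $p$ has no positive recurrent state. Every invariant probability measure with finite flux is a mixture of product measures $\nu_\lambda$ such that*
$$\lambda(y)=\sum_x\lambda(x)p(x,y)\qquad\text{whenever }\lambda(y)<g_y(\infty).$$
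*In particular, those carried by $\mathbb N^V$ are mixtures of measures $\nu_\lambda$ with $\Pi\lambda=\lambda$.*

**Corollary 2.** *In the lattice model, for every dimension and every environment, the extremal invariant measures on $\mathbb N^{\mathbb Z^d}$ are exactly the $\nu_\lambda$ with $\lambda$ constant and $\lambda<\alpha(x)$ for all $x$.*

Convergence *in density* means convergence along a set of times of asymptotic Lebesgue density one.

**Theorem 3 (arbitrary initial laws).** *In the lattice model, for every environment and every initial law $\mu$, there is a set of times of density one along which all limit points of $\mu S_t$ are invariant. They are therefore mixtures of product measures.*

Now let $\alpha$ be a stationary ergodic random field with $c=\operatorname{ess\,inf}\alpha(0)>0$. For $\lambda\in[0,c]$ put
$$r_\lambda(x)=\nu_\lambda(\eta(x)),\qquad R(\lambda)=\mathbb E\, r_\lambda(0),\qquad \rho_c=R(c)\in(0,\infty].$$
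The function $R$ is continuous and strictly increasing. The homogeneous model is the case $\alpha\equiv1$, $\rho_c=\infty$.

**Theorem 4 (ergodic initial states).** *In the lattice model, let $(\alpha,\eta_0)$ be jointly stationary and ergodic, with $\rho=\mathbb E\eta_0(0)<\infty$. Put $\lambda=R^{-1}(\rho\wedge\rho_c)$. For every continuous $f$,*
$$\lim_{t\to\infty}\mathbb E\,|S_tf(\eta_0)-\nu_\lambda(f)|=0 .$$

Let $Z$ be the reversed random walk, with transition operator $\Pi$ and $Z_0=0$. When $\rho_c<\infty$, define
$$W_n(\eta)=\sup_{\tau\le n}E\sum_{j<\tau}\big(\rho_c-\eta(Z_j)\big),$$
where the supremum is over stopping times of $Z$. Allowing independent extra randomness does not change the supremum.

**Theorem 5 (the critical measure).** *In the lattice model, suppose $\rho_c<\infty$. For almost every $\alpha$, the following hold for all $\eta\in\mathbb N^{\mathbb Z^d}$.*

*(a) If $W_n(\eta)=o(n)$, then $\delta_\eta S_t\to\nu_c$ in density.*

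*(b) If $\eta$ is bounded, the converse holds.*

For $d=1$ and $p(1)=1$, the condition $W_n=o(n)$ is exactly (2). For any kernel, it holds whenever $\liminf n^{-1}\sum_{j<n}\eta(Z_j)\ge\rho_c$ almost surely. No convexity is needed.

For unbounded rates I have not removed the finite flux assumption in Theorem 1. Theorems 3 and 5 allow an exceptional set of times of density zero, which the one-dimensional results of [BMRS1, BMRS3] do not need.

**Method.** Let $m_y$ be the unnormalized law of the other particles at an instant when a particle leaves $y$. These measures satisfy a closed linear system. A Liouville theorem for this system shows that if $\mu$ is invariant, then each $m_y$ is invariant. For extremal $\mu$ this forces $m_y$ to be a multiple of $\mu$, which characterizes product measures. The intuition that a long chain of queues smooths any input comes from Mountford and Prabhakar [MP].

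We use the Choquet–Deny theorem several times: in the lattice model, a bounded function harmonic for $p$ or for its reversal is constant.

## 2. A commutation relation

Kernels act on measures from the right, $\|\cdot\|$ is the total variation norm, and $Dm$ is the measure with density $D$ with respect to $m$. We set $\infty\pm1=\infty$.

**Construction.** For each pair $(x,y)$ take an independent Poisson process on $(0,\infty)^2$ with intensity $p(x,y)\,dt\,du$. A point $(t,u)$ moves a particle from $x$ to $y$ if $u<g_x(\eta_{t-})$. This defines an order-preserving evolution of *finite* configurations, meaning those with finitely many particles in total. For general $\eta$, let $\eta_t$ be the supremum of $\zeta_t$ over finite $\zeta\le\eta$. Then
$$\eta^n\uparrow\eta\quad\Longrightarrow\quad\eta^n_t\uparrow\eta_t, \tag{3}$$
and the Markov property passes to the limit. By continuity in the initial configuration, this process agrees with that of [A] on its state space, and with the usual Feller process in the lattice model.

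Define
$$\nabla_yf(\eta)=f(\eta+\delta_y)-f(\eta),\qquad A_yf(\eta)=g_y(\eta)f(\eta-\delta_y),\qquad D_y=\nabla_yg_y,$$
with $D_y=0$ when $\eta(y)=\infty$. Assumption (1) gives $0\le D_y\le1$.

**The second-class particle.** Given the trajectory $(\eta_s)$, let $X_s$ jump from $z$ to $z'$ at rate $D_z(\eta_s)p(z,z')$. Let $q_t(x,y)$ be its conditional transition probability from time $0$ to time $t$. Its successive positions follow a $p$-chain, and its jump rate is at most one.

Comparing generators shows that $\eta_t+\delta_{X_t}$ is a zero-range process. Hence, for continuous $f$,
$$\nabla_xS_tf(\eta)=E_\eta\sum_yq_t(x,y)\nabla_yf(\eta_t). \tag{4}$$
This holds for finite $\eta$. In the lattice model it extends by (3) to all $\eta$ and local continuous $f$.

Put $H_y=\sum_xp(x,y)A_x-A_y$. Since
$$f(\eta-\delta_x+\delta_y)-f(\eta)=(\nabla_yf-\nabla_xf)(\eta-\delta_x),$$
we have
$$L=\sum_yH_y\nabla_y. \tag{5}$$
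The operators $A_x$ commute with each other, and $\nabla_zA_y=A_y\nabla_z+\mathbf 1_{z=y}D_y$. Therefore
$$LA_y=A_yL+H_yD_y. \tag{6}$$

**Lemma 6.** *Let $\mu$ be a probability measure. Put $m_x(t)=\mu S_tA_x$ and $\chi_y=(\Pi m)_y-m_y$. If $\|m_y(t)\|$ and $\sum_xp(x,y)\|m_x(t)\|$ are bounded in $t$, then*
$$m_y(t)=m_y(0)S_t+\int_0^t\big(D_y\chi_y(s)\big)S_{t-s}\,ds. \tag{7}$$

*Proof.* On configurations with at most $n$ particles, all operators in (6) are bounded. Differentiating $S_sA_yS_{t-s}f$ in $s$ gives, at every finite configuration,
$$S_tA_yf=A_yS_tf+\int_0^tS_sH_yD_yS_{t-s}f\,ds.$$
Take $f$ continuous, evaluate at finite truncations $\eta^n\uparrow\eta$, and integrate over $\eta\sim\mu$.

The integrands converge by (3). For the factor $D_y$, note that either $g_y$ is bounded, so that $D_y$ is continuous, or $\eta_s(y)<\infty$ almost surely. The bound $g_x(\eta_s^n)\le g_x(\eta_s)$ gives dominated convergence. ∎

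## 3. A Liouville theorem

In this section $(S_t)$ is any measurable Markov semigroup. For finite signed measures, write $m\mathcal L=v$ to mean
$$mS_t-m=\int_0^tvS_s\,ds\qquad\text{for all }t\ge0.$$
Let $J=\int_0^\infty e^{-t}S_t\,dt$, which is a Markov kernel. Then $m\mathcal L=v$ implies $mJ-m=vJ$.

**Lemma 7.** *If $0\le D\le1$ and $\chi\mathcal L=D\chi+u$, then*
$$\|D\chi\|\le\|uJ\|,\qquad \int JD\,d|\chi|\le2\|uJ\|.$$

*Proof.* The identity $\chi J-\chi=(D\chi+u)J$ rearranges to $\chi=[(1-D)\chi]J-uJ$. Thus
$$|\chi|\le\big[(1-D)|\chi|\big]J+|uJ|.$$
Taking total masses gives $\|\chi\|\le\|\chi\|-\|D\chi\|+\|uJ\|$, which is the first claim. Next integrate $1-D$ against the weaker inequality $|\chi|\le|\chi|J+|uJ|$. This gives $\int JD\,d|\chi|\le\|D\chi\|+\|uJ\|$. ∎

**Proposition 8.** *Let $\Pi$ be defined from any nonnegative matrix $p$, and let $h:V\to[0,\infty)$ satisfy $\Pi h\le h$. Let $0\le D_y\le 1$ be measurable functions and let $0\le\varepsilon\le1/4$. Suppose that signed measures $m_y$, with $\chi_y=(\Pi m)_y-m_y$, satisfy*
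$$m_y\mathcal L=v_y:=-D_y\chi_y+b_y,\qquad \|m_y\|\le h(y),\qquad\|b_y\|\le\varepsilon h(y).$$
*Put $\kappa_\varepsilon=3/\log(1/(2\varepsilon))$, with $\kappa_0=0$. Then*
$$\|v_y\|\le\kappa_\varepsilon h(y),\qquad \int JD_y\,d|\chi_y|\le2(\kappa_\varepsilon+\varepsilon)h(y).$$

*Proof.* Let $\kappa$ be the least nonnegative constant such that $\|v_y\|\le\kappa h(y)$ for all $y$. The hypotheses give $\kappa\le3$.

Fix $y$, and put $\sigma=(\Pi m)_y$ and $u=(\Pi v)_y$. Both series converge in norm, and
$$\sigma\mathcal L=u,\qquad\|\sigma\|\le h(y),\qquad\|u\|\le\kappa h(y).$$
Hence $\|\sigma S_t-\sigma\|\le h(y)\min(\kappa t,2)$. If $\kappa>0$, then
$$\|uJ\|=\|\sigma J-\sigma\|\le h(y)\int_0^\infty e^{-t}\min(\kappa t,2)\,dt=\kappa\,(1-e^{-2/\kappa})\,h(y).$$
On the other hand,
$$\chi_y\mathcal L=u-v_y=D_y\chi_y+(u-b_y). \tag{8}$$
By Lemma 7,
$$\|v_y\|\le\|uJ\|+2\varepsilon h(y)\le\big[\kappa(1-e^{-2/\kappa})+2\varepsilon\big]h(y).$$
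This holds for every $y$, so the minimality of $\kappa$ gives $\kappa e^{-2/\kappa}\le2\varepsilon$. Since $\kappa\ge e^{-1/\kappa}$, we obtain $\kappa\le\kappa_\varepsilon$.

The second assertion follows from (8) and the second bound of Lemma 7. ∎

## 4. Proof of the classification

Every invariant probability measure is a mixture of extremal ones [D]. Finite flux passes to almost every component. So let $\mu$ be extremal with finite flux. The stationary process is then ergodic. Put
$$m_y=\mu A_y,\qquad h(y)=\|m_y\|=\mu(g_y).$$

If $\mu(\eta(x)=\infty)>0$, then $g_x$ is bounded, and the event $\{\eta(x)=\infty\}$ is absorbing. By ergodicity it has probability one. Thus the set $\Gamma$ of sites with infinitely many particles is deterministic.

**Step 1: flux balance.** Fix $z\notin\Gamma$ and $k\in\mathbb N$. For $f=\mathbf 1\{\eta(z)>k\}$,
$$Lf=\sum_xp(x,z)\,g_x\mathbf 1\{\eta(z)=k\}-g_z(k+1)\mathbf 1\{\eta(z)=k+1\}.$$
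Evaluate $S_1f-f=\int_0^1S_sLf\,ds$ at finite truncations of $\eta\sim\mu$, and take expectations. The left side tends to zero by invariance. The negative term converges by bounded convergence. Fatou's lemma gives
$$\sum_xp(x,z)\,\mu\big(g_x\mathbf 1\{\eta(z)=k\}\big)\le g_z(k+1)\,\mu(\eta(z)=k+1). \tag{9}$$
Summing over $k$ yields $\Pi h(z)\le h(z)<\infty$. Dominated convergence therefore applies, and (9) is an equality.

In particular, $\mu(\eta(z)=k)=0$ implies $\mu(\eta(z)=k+1)=0$. Since $\eta(z)$ is finite almost surely,
$$\mu(\eta(z)=0)>0\qquad(z\notin\Gamma). \tag{10}$$

**Step 2: each $m_y$ is invariant.** For $y\notin\Gamma$, Lemma 6 gives $m_y\mathcal L=-D_y\chi_y$. For $y\in\Gamma$, the measure $m_y=h(y)\mu$ is invariant and $D_ym_y=0$.

Replace the columns $p(\cdot,y)$ with $y\in\Gamma$ by zero. For the resulting matrix, the hypotheses of Proposition 8 hold with $\varepsilon=0$. Hence
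$$m_yS_t=m_y\qquad\text{for all }y\text{ and }t. \tag{11}$$

**Step 3: $m_y=h(y)\mu$.** Let $f$ be continuous with $|f|\le1$, depending on a finite set $\Lambda\subset V\setminus\Gamma$. Fix $K>0$ and put
$$\beta_z(\zeta)=P_\zeta\big(\zeta_s(z)>0\text{ for a.e. }s\le K\big).$$
This is an increasing function of $\zeta$.

Take $\eta$ finite and start a second-class particle at $y$. Its expected number of jumps from $z$ by time $T$ is at most
$$\gamma_z(T)=\sum_jp^j(y,z)\,P(\mathrm{Poisson}(T)>j).$$
Since $z$ is not positive recurrent, $\gamma_z(T)=o(T)$.

If $X_t=z$, then either $X$ jumps from $z$ during $(t,t+K]$, or $z$ stays occupied in $\eta_s+\delta_{X_s}$ throughout that interval. By (4),
$$\int_0^T|\nabla_yS_tf(\eta)|\,dt\le2\sum_{z\in\Lambda}\Big[K\gamma_z(T+K)+\int_0^TS_t\beta_z(\eta+\delta_y)\,dt\Big].$$
This extends to every $\eta$: the left side converges along truncations by (3), and the right side is increasing in $\eta$.

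Integrate against $m_y$. For bounded $F$ we have $m_y(F(\cdot+\delta_y))=\mu(g_yF)$. Together with (11), this gives
$$m_y(\nabla_yS_tf)=\mu(g_yS_tf)-m_y(f).$$
Divide by $T$ and let $T\to\infty$. Ergodicity and the integrability of $g_y$ give
$$|h(y)\mu(f)-m_y(f)|\le2h(y)\sum_{z\in\Lambda}\mu(\beta_z).$$
By (10) and ergodicity, the right side tends to zero as $K\to\infty$. Both measures are carried by configurations that are infinite on $\Gamma$. Hence $m_y=h(y)\mu$.

**Step 4: product form.** For finite $\Lambda\subset V\setminus\Gamma$, $y\in\Lambda$ and $k\in\mathbb N^\Lambda$, Step 3 says that
$$g_y(k_y+1)\,\mu(\eta|_\Lambda=k+\delta_y)=h(y)\,\mu(\eta|_\Lambda=k).$$
Thus $\mu(\eta|_\Lambda=k)$ is proportional to $\prod_{y\in\Lambda}h(y)^{k_y}/(g_y(1)\cdots g_y(k_y))$. Summability forces $h(y)<g_y(\infty)$ off $\Gamma$. So $\mu=\nu_h$, and equality in (9) gives $\Pi h=h$ off $\Gamma$. This proves Theorem 1. ∎

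**Proof of Corollary 2.** All fluxes are at most one, and the walk has no positive recurrent state. By Theorem 1 and Choquet–Deny, every extremal invariant measure on $\mathbb N^{\mathbb Z^d}$ has the stated form.

Conversely, decompose $\nu_\lambda$ into extremal measures: $\nu_\lambda=\int\nu_\ell\,\gamma(d\ell)$. Integrating the functions $A_01$ and $A_0^21$ gives $\int\ell\,d\gamma=\lambda$ and $\int\ell^2d\gamma=\lambda^2$. Hence $\gamma=\delta_\lambda$. ∎

## 5. Arbitrary initial laws

From now on we work in the lattice model. Call $f$ *finitary* if it depends only on $(\eta(y)\wedge K)_{y\in\Lambda}$, for some integer $K$ and finite $\Lambda$. Put
$$\langle\varphi\rangle_T=\int_0^\infty T^{-1}e^{-t/T}\varphi(t)\,dt.$$

**Lemma 9.** *Let $m_y(t)$ be signed measures, measurable in $t$, that satisfy (7) with $\chi=\Pi m-m$. Suppose $\|m_y(t)\|\le M$ for all $y$ and $t$. For finitary $f$ and $T\ge8$,*
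$$\Big\langle\sum_y|\chi_y(t)(\nabla_yf)|\Big\rangle_T\le\frac{CM}{\log T},$$
*where $C$ depends only on $f$, $g(1)$ and a positive lower bound for $\alpha$ on $\Lambda$.*

*Proof.* Let $\tilde S_s$ be the semigroup of the space-time process on $[0,\infty)\times\mathbf X$. Define
$$\tilde m_y(dt,d\eta)=T^{-1}e^{-t/T}\,dt\;m_y(t)(d\eta),$$
and define $\tilde\chi_y$ likewise. With $G=\int_0^\infty e^{-s/T}\tilde S_s\,ds$, equation (7) becomes
$$\tilde m_y=\big(T^{-1}\delta_0\otimes m_y(0)+D_y\tilde\chi_y\big)G.$$
The resolvent identity $(aG)\mathcal L=T^{-1}aG-a$ gives
$$\tilde m_y\mathcal L=-D_y\tilde\chi_y+T^{-1}\big(\tilde m_y-\delta_0\otimes m_y(0)\big).$$
Since $\Pi1=1$, Proposition 8 applies with $h\equiv M$ and $\varepsilon=2/T$. It gives
$$\int JD_y\,d|\tilde\chi_y|\le CM/\log T.$$

It now suffices to show $|\nabla_yf|\le C\,JD_y$, because we can then integrate $\operatorname{sign}\big(\chi_y(t)(\nabla_yf)\big)\nabla_yf(\eta)$ against $\tilde\chi_y$.

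We have $\nabla_yf(\eta)=0$ unless $y\in\Lambda$ and $\eta(y)<K$. With probability bounded below, at least $K$ Poisson points with $u<g_y(1)$ start at $y$ during $[0,1]$, and no point with $u<1$ ends at $y$ during $[0,2]$. On this event $y$ is empty during $[1,2]$, so $D_y=g_y(1)$ there. Thus $JD_y$ is bounded below on $\{\eta(y)<K\}$. ∎

**Proof of Theorem 3.** By (5) and Lemmas 6 and 9, every finitary $f$ satisfies
$$\big\langle|\mu S_t(Lf)|\big\rangle_T\le C/\log T.$$
Enumerate the rational-valued finitary functions as $f_i$. The function $\sum_i2^{-i}\min(1,|\mu S_t(Lf_i)|)$ has Cesàro limit zero, so it tends to zero in density. Every limit point along the corresponding times annihilates all the $Lf_i$.

By uniform approximation, it annihilates $Lf$ for every continuous local $f$. These functions form a core ([Li, Theorem I.3.9] and [BMRS1, Appendix B]). Hence the limit point is invariant. ∎

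## 6. Ergodic initial states

### 6.1 Three tools

First, the environment seen from $Z$ is stationary and ergodic. So for any bounded stationary field $\varphi$ that is a function of $\alpha$, almost surely $n^{-1}\sum_{j<n}\varphi(Z_j)\to\mathbb E\varphi(0)$. Consequently, for almost every $\alpha$,
$$E\max_{k\le n}\Big|\sum_{j<k}\big(\varphi(Z_j)-\mathbb E\varphi(0)\big)\Big|=o(n). \tag{12}$$

Second, we use the upper bound of [BMRS1, Theorem 2.1]. Suppose that $\alpha>c$ everywhere and that, from every starting point, $\liminf_j\alpha(Z_j)=c$ almost surely. Then for every $\eta\in\mathbb N^{\mathbb Z^d}$ and every bounded local increasing $f$,
$$\limsup_{t\to\infty}S_tf(\eta)\le\nu_c(f). \tag{13}$$
If $\rho_c<\infty$, both hypotheses hold for almost every $\alpha$.

The third tool interpolates between two configurations $\xi,\eta\in\mathbb N^{\mathbb Z^d}$. Put $\Delta=\eta-\xi$. For $\theta\in(0,1)$, take independent variables $B(x)$ and define $w(x)$ by
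$$\begin{array}{lll}
B(x)\sim\mathrm{Bin}(\Delta(x),\theta),& w(x)=\dfrac{\Delta(x)-B(x)}{1-\theta},&\text{if }\Delta(x)\ge0,\\[3mm]
B(x)\sim\mathrm{Bin}(|\Delta(x)|,1-\theta),& w(x)=-\dfrac{|\Delta(x)|-B(x)}{\theta},&\text{if }\Delta(x)<0.
\end{array}$$
Let $\zeta=\eta\wedge\xi+B$. The weight $w(x)$ has the sign of $\Delta(x)$ and has mean $\Delta(x)$.

**Lemma 10.** *If $F$ is continuous and $\sum_x|\Delta(x)|\,\|\nabla_xF\|_\infty<\infty$, then*
$$F(\eta)-F(\xi)=\int_0^1E_\theta\sum_xw(x)\nabla_xF(\zeta)\,d\theta.$$
*If $F$ is continuous and increasing, and only $\sum_x\Delta(x)^-\|\nabla_xF\|_\infty<\infty$ is assumed, the inequality "$\ge$" holds.*

*Proof.* For $B\sim\mathrm{Bin}(n,\theta)$,
$$\frac d{d\theta}E\,\varphi(B)=E\Big[\frac{n-B}{1-\theta}\big(\varphi(B+1)-\varphi(B)\big)\Big].$$
This proves the formula when $\Delta$ has finite support. In general, replace $\eta$ by $\xi$ outside a large box and let the box grow. Use dominated convergence, except for the positive terms in the second assertion, where Fatou's lemma applies. ∎

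For local continuous $f$, formula (4) gives $\sum_x\|\nabla_xS_tf\|_\infty\le C_f(1+t)$, with termwise bounds independent of $\alpha$. Indeed, the second-class particle jumps at rate at most one, and $p$ is doubly stochastic. This verifies the summability conditions in both applications below.

### 6.2 Proof of Theorem 4

Suppose first that $\rho<\rho_c$. Given $(\alpha,\eta_0)$, sample $\xi_0\sim\nu_\lambda$.

**Step 1: convergence on average in time.** Fix $\theta$ and a finitary $f$, and interpolate between $\xi_0$ and $\eta_0$. Construct $\xi_0$ and $B$ from i.i.d. variables attached to the sites. All the fields are then jointly stationary and ergodic, and $\mathbb Ew(0)=\rho-R(\lambda)=0$.

For every $\delta>0$ we can write
$$w=(\Pi\psi-\psi)+w',$$
with $\psi$ a bounded stationary field and $\mathbb E|w'(0)|\le\delta$. This follows from Hahn–Banach in $L^1$. A bounded stationary field orthogonal to all $\Pi\psi-\psi$ is $p$-harmonic. By Choquet–Deny and ergodicity it is a deterministic constant, and so it is orthogonal to $w$.

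By (4) and translation invariance, for every $t$,
$$\mathbb E\Big|\sum_xw'(x)\nabla_xS_tf(\zeta)\Big|\le C_f\,\mathbb E\sum_x|w'(x)|\,q_t(x,0)=C_f\,\mathbb E|w'(0)|\le C_f\delta. \tag{14}$$

For the other term, condition on all the initial fields and run the process $\zeta_t$ from $\zeta$. Solve
$$\partial_t\psi_t(y)=D_y(\zeta_t)\,(\Pi\psi_t-\psi_t)(y),\qquad\psi_0=\psi.$$
The maximum principle gives $\|\psi_t\|_\infty\le\|\psi\|_\infty$. The field $v_t=\Pi\psi_t-\psi_t$ solves
$$\partial_tv_t=\Pi(Dv_t)-Dv_t,$$
which is the forward equation of the second-class particle. Bounded solutions are unique, so $v_t(y)=\sum_xv_0(x)q_t(x,y)$.

Define signed measures by $m_y(t)(F)=E_\zeta[\psi_t(y)F(\zeta_t)]$. Then $\chi_y(t)(F)=E_\zeta[v_t(y)F(\zeta_t)]$. Since $\psi_s$ is adapted, the Markov property shows that these measures satisfy (7). By (4),
$$\sum_xv_0(x)\nabla_xS_tf(\zeta)=\sum_y\chi_y(t)(\nabla_yf).$$
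By Lemma 9, the $\langle\cdot\rangle_T$-average of the absolute value is at most $C\|\psi\|_\infty/\log T$.

Let $T\to\infty$ and then $\delta\to0$. Next integrate over $\theta$. The computation in (14), applied to $w$, provides the dominating constant $C_f\mathbb E|\Delta(0)|$. By Lemma 10,
$$\big\langle\mathbb E|S_tf(\eta_0)-S_tf(\xi_0)|\big\rangle_T\longrightarrow0.$$
By diagonalization, there are times $t_k\to\infty$ such that $(\alpha,\eta_{t_k})$ converges in law to $(\alpha,\xi_0)$.

**Step 2: all times.** We use the classical discrepancy argument [Li, Chapter VIII]. Run $\eta_t$ and $\xi_t$ with the same Poisson points, and put
$$\Theta(t)=\mathbb E|\eta_t(0)-\xi_t(0)|.$$
Discrepancies move, or annihilate in pairs of opposite sign. By translation invariance, $\Theta(t)-\Theta(t+s)$ is twice the expected number of annihilations at the origin during $(t,t+s]$. So $\Theta$ is nonincreasing, and this expected number tends to zero as $t\to\infty$.

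Fix $x\ne y$. Since the support of $p$ generates $\mathbb Z^d$, there are self-avoiding $p$-paths from $x$ and from $y$ to a common endpoint. Suppose that $\eta_t-\xi_t$ has opposite signs at $x$ and $y$, and that all occupation numbers on these paths are at most $K$. With probability bounded below, the Poisson points touching the paths during $(t,t+1]$ do only the following: they sweep all particles of both configurations along the first path to its endpoint, and then along the second. This forces an annihilation on the paths. Hence the probability of the supposed situation tends to zero.

Let $(\eta,\xi)$ be a subsequential limit in law of $(\eta_{t_k},\xi_{t_k})$. It is stationary, and both marginals have the ergodic law of $\xi_0$. By the previous paragraph, almost surely $\eta\le\xi$ or $\eta\ge\xi$. Both configurations have spatial density $\rho$, so $\eta=\xi$.

The law of $\xi_t(0)$ is fixed and integrable, and $\mathbb E\eta_t(0)=\mathbb E\xi_t(0)=\rho$. Therefore
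$$\Theta(t_k)=2\,\mathbb E\big(\xi_{t_k}(0)-\eta_{t_k}(0)\big)^+\to0.$$
By monotonicity, $\Theta(t)\to0$. Given $(\alpha,\eta_0)$, the law of $\xi_t$ is $\nu_\lambda$. This proves the theorem for $\rho<\rho_c$.

**Step 3: $\rho\ge\rho_c$.** For $\ell<c$, thin $\eta_0$ independently to density $R(\ell)$. For local continuous increasing $f$, monotonicity and the case already proved give
$$\mathbb E\big(S_tf(\eta_0)-\nu_\ell(f)\big)^-\to0.$$
Let $\ell\uparrow c$ and combine with (13). Such functions span a dense subspace of $C(\mathbf X)$. ∎

## 7. Proof of Theorem 5

Fix an environment for which (13) holds, and for which (12) holds for the following countable family of fields:

- $r_\lambda$, for rational $\lambda<c$;
- $\mathbf 1\{\alpha(\cdot)\le c+\delta\}$, for rational $\delta>0$;
- a dense family of continuous functions of the shifted environment.

Below, $\lambda<c$ is rational. Note that $r_\lambda$ is bounded.

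### 7.1 Sufficiency

Let $U_t=\int_0^tS_sg_0\,ds$ be the expected number of jumps from the origin by time $t$. It is continuous and increasing, and $\nu_\lambda(U_t)=\lambda t$. We first show that
$$\liminf_{t\to\infty}U_t(\eta)/t\ge c. \tag{15}$$
Interpolate between $\xi\sim\nu_\lambda$ and $\eta$, and fix $\theta$.

**A stopping time representation.** By (4), $\nabla_xU_t(\zeta)$ is the expected number of jumps from $0$, by time $t$, of a second-class particle started at $x$.

Take $Z$ independent of $w$ and of the trajectory $(\zeta_s)$. For each index $i\ge0$ take an independent unit Poisson process on $(0,\infty)\times(0,1)$. Call its point $(s,u)$ *open* if $u<D_{Z_i}(\zeta_s)$. Start a traveller at each index $j$ at time zero. A traveller at index $i$ moves to $i-1$ at the next open point of process $i$. Let $T_j$ be the time at which traveller $j$ leaves index $0$.

Travellers cannot overtake each other, so $T_0\le T_1\le\cdots$. Put $N=\#\{j:T_j\le t\}$. Then:

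- Given all the other randomness, $\{N>j\}=\{T_j\le t\}$ depends only on $Z_0,\dots,Z_j$. So $N$ is a stopping time of $Z$.
- Given $Z$, $w$ and $(\zeta_s)$, the variable $N$ is stochastically at most $\mathrm{Poisson}(t)$, because $D_y\le1$.

The probability that $Z$ follows $z_0,\dots,z_j$ equals the probability that a $p$-chain started at $z_j$ follows $z_j,\dots,z_0$. Hence, given $\zeta$, the quantity $P(Z_j=x,\,T_j\le t)$ is the probability that the second-class particle from $x$ makes its $(j+1)$-st jump from $0$ and by time $t$. Summing over $j$ and $x$,
$$E\sum_xw(x)\nabla_xU_t(\zeta)=E\sum_{j<N}w(Z_j). \tag{16}$$

**A lower bound for (16).** Fix $\delta>0$ with $(1-\delta)\rho_c\ge R(\lambda)$. The variables
$$\varphi(x)=w(x)-\eta(x)+r_\lambda(x)$$
are independent and centred, and $E\varphi(x)^4\le C_{\theta,\lambda}(1+\eta(x))^2$. Put
$$\varphi'(x)=\varphi(x)\mathbf 1\{\eta(x)\le K\},\qquad Y(x)=\big(\varphi(x)+\delta\eta(x)\big)^-\mathbf 1\{\eta(x)>K\}.$$
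When $\eta(x)>K$ we have $Y(x)\le\varphi(x)^4/(\delta\eta(x))^3$. So we can choose $K$ with $\sup_xEY(x)\le\delta$. Moreover,
$$w\ge(1-\delta)\eta-r_\lambda+\varphi'-Y. \tag{17}$$

We claim that
$$E\max_{k\le n}\Big|\sum_{j<k}\varphi'(Z_j)\Big|=o(n). \tag{18}$$
Each partial sum has second moment at most $C\sum_{i,j<n}P(Z_i=Z_j)=o(n^2)$. This handles the indices $k$ on a grid of mesh $\lceil\varepsilon n\rceil$. By Cauchy–Schwarz, the largest oscillation between grid points is at most $\big(\lceil\varepsilon n\rceil\sum_{j<n}\varphi'(Z_j)^2\big)^{1/2}$, whose mean is $O(\sqrt\varepsilon\,n)$. This proves (18).

Take $n=\lceil2t\rceil$ and $\tau=N\wedge n$. By (12), (17), (18) and the hypothesis $W_n=o(n)$,
$$E\sum_{j<\tau}w(Z_j)\ge(1-\delta)(\rho_cE\tau-W_n)-R(\lambda)E\tau-\delta n-o(n)\ge-\delta n-o(n).$$
Since $Ew(x)^-\le r_\lambda(x)\le C_\lambda$, the terms with $n\le j<N$ contribute at least
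$$-C_\lambda\sum_{j\ge n}P(\mathrm{Poisson}(t)>j)=-o(1).$$
The same estimate shows that (16) is at least $-C_\lambda t$, uniformly in $\theta$.

As $\delta$ is arbitrarily small, (16) divided by $t$ has a nonnegative lower limit. Lemma 10 and Fatou's lemma in $\theta$ give $\liminf U_t(\eta)/t\ge\lambda$. Letting $\lambda\uparrow c$ proves (15).

**Identification of the limit.** Along the times given by Theorem 3, every limit point of $\delta_\eta S_t$ is invariant. By (13) it is carried by $\mathbb N^{\mathbb Z^d}$. By Corollary 2 it is a mixture of measures $\nu_\ell$ with $\ell\le c$.

Also, (13) and (15) imply that $S_tg_0(\eta)\to c$ in density. The only such mixture with flux $c$ is $\nu_c$. This proves (a).

### 7.2 Necessity

Suppose $\eta\le M$ and $\delta_\eta S_t\to\nu_c$ in density. Put
$$\rho_t(x)=E\eta_t(x),\qquad u_t(x)=\int_0^tS_sg_x(\eta)\,ds\in[0,\alpha(x)t].$$
Then $u_t(0)=ct+o(t)$. Conservation of particles gives $\Pi u_t-u_t=\rho_t-\eta$. So, for bounded stopping times $\tau\le\tau'$,
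$$Eu_t(Z_{\tau'})-Eu_t(Z_\tau)=E\sum_{\tau\le j<\tau'}(\rho_t-\eta)(Z_j). \tag{19}$$
Fix $K$, and put $T=Kn$, $\bar\mu=T^{-1}\int_0^T\delta_\eta S_t\,dt$ and $\bar\rho(x)=T^{-1}\int_0^T\rho_t(x)\,dt$.

**Step 1: slow sites.** For $\tau\le n$, let $\tau'$ be the first $j\ge\tau$ with $\alpha(Z_j)\le c+\delta$, capped at $\tau+\lceil\delta n\rceil$. By (12), the probability of reaching the cap tends to zero, uniformly in $\tau$. By (19),
$$Eu_t(Z_\tau)\le Eu_t(Z_{\tau'})+M\lceil\delta n\rceil\le(c+\delta+o(1))\,t+M\lceil\delta n\rceil.$$
Since $\delta$ is arbitrarily small, $Eu_t(Z_\tau)-u_t(0)\le o(n)$, uniformly in $\tau\le n$ and $t\le T$.

Apply (19) to the pair $(0,\tau)$ and average over $t\le T$. This gives $E\sum_{j<\tau}(\bar\rho-\eta)(Z_j)\le o(n)$. Using (12) for $r_\lambda$, we conclude that
$$\frac{W_n}n\le\rho_c-R(\lambda)+\frac1n\sum_{j<n}E\,(r_\lambda-\bar\rho)^+(Z_j)+o(1). \tag{20}$$

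**Step 2: the local state along the walk.** Recentre the pair $(\alpha,\bar\mu)$ at $Z_j$, with $j$ uniform in $\{0,\dots,n-1\}$. Let $(\alpha',\mu')$ be a subsequential limit in law as $n\to\infty$. It has the following properties.

- By (12), $\alpha'$ has the law of the random environment. So $\inf\alpha'=c$ almost surely.
- The law of $(\alpha',\mu')$ is invariant under a shift by one step of $Z$. By Choquet–Deny, it is invariant under all shifts.
- Almost surely $\mu'$ is invariant in the environment $\alpha'$, because $|\bar\mu(Lf)|\le2\|f\|_\infty/T$ for local continuous $f$.
- By (19) for the pair $(0,n)$, we have $\sum_{j<n}E\bar\rho(Z_j)\le(M+K)n$. By Fatou's lemma and shift invariance, $\mu'$ is carried by $\mathbb N^{\mathbb Z^d}$.
- By (19) for the pairs $(0,j)$, we have $Eu_T(Z_j)\ge u_T(0)-Mn$. So $E\mu'(g_0)\ge c-M/K$.

By Corollary 2, $\mu'=\int_{[0,c]}\nu_\ell\,\gamma(d\ell)$ in the environment $\alpha'$. Markov's inequality gives
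$$\gamma([0,\lambda))\le\frac{c-\mu'(g_0)}{c-\lambda}.$$
Let $\rho'$ be the mean occupation of the origin under $\mu'$. Computing $r_\lambda$ in the environment $\alpha'$, we get
$$E\big(r_\lambda(0)-\rho'\big)^+\le E\Big[r_\lambda(0)\,\frac{c-\mu'(g_0)}{c-\lambda}\Big]\le\frac{C_\lambda M}{K}.$$
The quantity $(r_\lambda(0)-\rho')^+$ is a bounded upper semicontinuous function of $(\alpha',\mu')$. Hence (20) yields
$$\limsup_n\frac{W_n}{n}\le\rho_c-R(\lambda)+\frac{C_\lambda M}{K}.$$
Let $K\to\infty$ and then $\lambda\uparrow c$. Since $W_n\ge0$, this proves (b). ∎

## References

[A] E. D. Andjel, Invariant measures for the zero range process. *Ann. Probab.* 10 (1982), 525–547.

[ACR] E. Andjel, C. Cocozza-Thivent, M. Roussignol, Quelques compléments sur le processus des misanthropes et le processus «zéro-range». *Ann. Inst. H. Poincaré Probab. Statist.* 21 (1985), 363–382.

[AFGL] E. D. Andjel, P. A. Ferrari, H. Guiol, C. Landim, Convergence to the maximal invariant measure for a zero-range process with random rates. *Stochastic Process. Appl.* 90 (2000), 67–81.

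[BFL] I. Benjamini, P. A. Ferrari, C. Landim, Asymmetric conservative processes with random rates. *Stochastic Process. Appl.* 61 (1996).

[BM] C. Bahadoran, T. Mountford, Convergence and local equilibrium for the one-dimensional nonzero mean exclusion process. *Probab. Theory Related Fields* 136 (2006).

[BMRS1] C. Bahadoran, T. Mountford, K. Ravishankar, E. Saada, Supercritical behavior of asymmetric zero-range process with sitewise disorder. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017). arXiv:1411.4305.

[BMRS2] C. Bahadoran, T. Mountford, K. Ravishankar, E. Saada, Supercriticality conditions for asymmetric zero-range process with sitewise disorder. arXiv:1411.4318.

[BMRS3] C. Bahadoran, T. Mountford, K. Ravishankar, E. Saada, Quenched convergence and strong local equilibrium for asymmetric zero-range process with site disorder. arXiv:1804.06148.

[D] E. B. Dynkin, Sufficient statistics and extreme points. *Ann. Probab.* 6 (1978).

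[FS] P. A. Ferrari, V. V. Sisko, Escape of mass in zero-range processes with random rates. arXiv:math/0609469.

[La] C. Landim, Conservation of local equilibrium for attractive particle systems on $\mathbb Z^d$. *Ann. Probab.* 21 (1993).

[Li] T. M. Liggett, *Interacting Particle Systems*. Springer, 1985.

[MP] T. Mountford, B. Prabhakar, On the weak convergence of departures from an infinite series of ·/M/1 queues. *Ann. Appl. Probab.* 5 (1995).

[S] S. Sethuraman, On extremal measures for conservative particle systems. *Ann. Inst. H. Poincaré Probab. Statist.* 37 (2001), 139–154.
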